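# The Pólya–Szegő conjecture for polygons on the sphere and in the hyperbolic plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$, the regular $n$-gon uniquely minimizes the first Dirichlet eigenvalue among simple geodesic polygons of given area with at most $n$ sides. We prove this in the hyperbolic plane, in the hemisphere and in the Euclidean plane. No convexity or smallness is assumed, and the proof contains no numerical estimates.

## 1. Introduction

Let $M_K$ be the unit sphere, the Euclidean plane or the hyperbolic plane, for $K=1,0,-1$. A *polygon* is the bounded open region enclosed by a simple closed chain of geodesic segments. If $K=1$, we require its closure to lie in an open hemisphere. Write $|P|$ for the area and $\lambda_1(P)$ for the first Dirichlet eigenvalue.

**Theorem 1.** *Let $K\in\{1,0,-1\}$ and $n\ge3$. Let $P\subset M_K$ be a polygon with at most $n$ sides, and let $R$ be the regular $n$-gon of the same area. Then*
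$$\lambda_1(P)\ge\lambda_1(R),$$
*with equality only if $P$ is congruent to $R$.*

The polygon $R$ exists, because $|P|<2\pi$ when $K=1$ and $|P|<(n-2)\pi$ when $K=-1$.

**Corollary 2.** *Let $S$ be a closed surface of curvature $K$ and Euler characteristic $\chi$, and suppose that $n=6-6\chi/k$ is an integer $\ge3$. Let a geodesic graph with all degrees at least three divide $S$ into $k$ faces $P_i$, each isometric to a polygon. Then $\max_i\lambda_1(P_i)\ge\lambda_1(R)$, where $R$ is the regular $n$-gon of area $|S|/k$.*

Thus the tetrahedral, cubical and dodecahedral partitions of the sphere are optimal among such partitions. So is every regular trivalent tiling of a closed hyperbolic surface.

### Previous results

Pólya and Szegő [PS] conjectured the case $K=0$ and proved it for $n=3,4$. Solynin and Zalgaller [SZ] proved the analogue for logarithmic capacity. Cheng, Gui, Hu and Li [CGHL] proved the conjecture for convex polygons with sufficiently many sides, by a Fourier analysis of the measure of exterior angles.

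In November 2026, Wang [W] and Li [L] proved the full Euclidean conjecture. Wang, and Bogosel, Bucur and Fragalà [BBF], proved the torsion analogue. Li also treated convex partitions in the flat case.

Both eigenvalue proofs use the Schwarz–Christoffel formula, scale invariance, and explicit numerical estimates for a convexity property of isosceles triangles. These tools do not carry over to $K\ne0$. Even for $K=0$, [BBF] asks for a transparent, human-verifiable proof.

In the hyperbolic plane, Karp and Peyerimhoff [KP] proved optimality of the regular polygon among triangles of given perimeter and among quadrilaterals in a given disc. For the area constraint with $K=\pm1$, I know of no earlier proof for any $n$.

### What is new

The cases $K=\pm1$ of Theorem 1 and Corollary 2 are new, and so is the proof for $K=0$. I follow the plan of [SZ, BBF, W, L]: cut the polygon into convex cells and compare each cell with an isosceles triangle. There are three new ingredients.

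- The convexity property follows from maximum principles for stream functions of Killing fields (§3).
- For $K\ge0$, the cell comparison follows from a correlation inequality of Ginibre type (§4).
- For $K=-1$, it follows from an extremal problem for curvature measures (§5).

## 2. Reduction to three propositions

A *cell* is a convex polygon $Q$ with a marked side, its *base*. Let $\mu(Q)$ be the first eigenvalue with Dirichlet condition on the base and Neumann condition elsewhere. The *opening* $\alpha(Q)$ is $\pi$ minus the sum of the exterior angles at the vertices off the base. For a triangle it is the apex angle. If the base angles are $\beta_1,\beta_2$, then Gauss–Bonnet gives
$$\alpha(Q)=\pi-\beta_1-\beta_2+K|Q|. \tag{2.1}$$

Fix $\lambda=\lambda_1(R)$. If $K=1$, then $\lambda>2$. Among isosceles triangles with a given apex angle, $\mu$ is continuous and strictly decreasing in the height, and tends to $\infty$ as the height tends to $0$.

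Let $I$ be the open set of $\alpha\in(0,\pi)$ for which some isosceles triangle with apex angle $\alpha$ has $\mu=\lambda$. Let $A(\alpha)$ be the area of that triangle. Cutting $R$ along its radii shows that $2\pi/n\in I$ and $|R|=nA(2\pi/n)$.

**Proposition A.** *The set $I$ is an interval $(0,\alpha_*)$. The function $A$ is smooth, and $A(0+)=0$, $A'>0$, $KA'<1$ and $A''>0$.*

Let $\Gamma=A^{-1}$ on $[0,|R|/n]$, and continue $\Gamma$ to $[0,\infty)$ by its tangent line. Then $\Gamma$ is increasing and concave, and strictly concave near $0$. Moreover $\Gamma(0)=0$ and $\Gamma(s)>\max(0,Ks)$ for $s>0$. Convexity of $A$ gives $\Gamma(A(\alpha))\ge\alpha$ on $I$. Hence, for isosceles triangles $T$,
$$\alpha(T)\ge\Gamma(|T|)\ \Longrightarrow\ \mu(T)\ge\lambda, \tag{2.2}$$
and a strict hypothesis gives a strict conclusion.

**Proposition B.** *Every cell with $\alpha(Q)\ge\Gamma(|Q|)$ has $\mu(Q)\ge\lambda$. If such a cell is a triangle and $\mu(Q)=\lambda$, then either its base angles are equal, or its ground state satisfies the Neumann condition along a chord perpendicular to the base.*

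Put $D(m,s)=m\Gamma(s/m)$. By concavity, $D$ is nondecreasing in both variables, and
$$D(m_1,s_1)+D(m_2,s_2)\le D(m_1+m_2,s_1+s_2). \tag{2.3}$$

**Proposition C.** *If a polygon $P$ has $m$ sides and $D(m,|P|)\le2\pi$, then it can be partitioned into finitely many cells $Q$ with bases on $\partial P$ and $\alpha(Q)\ge\Gamma(|Q|)$.*

**Proof of Theorem 1.** Restrict the ground state $u$ of $P$ to the cells of Proposition C, apply Proposition B, and sum. This gives
$$D(m,|P|)\le2\pi\ \Longrightarrow\ \lambda_1(P)\ge\lambda. \tag{2.4}$$
If $m\le n$ and $|P|=|R|$, then $D(m,|P|)\le D(n,|R|)=2\pi$. This proves the inequality.

Suppose equality holds. Then $u$ is the mixed ground state of each cell $Q$. It is therefore positive on the open Neumann sides of $Q$, so these lie in $P$.

Let $\sigma$ be the reflection in one such side. Uniqueness for the Cauchy problem and analyticity give $u=u\circ\sigma$ on the component $U$ of $P\cap\sigma P$ that contains the side. At a point of $\partial U$, one of $u$ and $u\circ\sigma$ vanishes, so both do. Hence $U=P=\sigma P$.

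Thus every Neumann side lies on a symmetry axis of $P$. All such axes pass through the centre $O$ of the smallest disc containing $P$. So $Q$ is a triangle with apex $O$.

In the second alternative of Proposition B, the perpendicular chord is also an axis, and we double one of the right triangles it cuts off. In either case we obtain an isosceles triangle with base on $\partial P$ and legs on symmetry axes. Repeated reflections of this base lie in the simple curve $\partial P$. So $P$ is a regular $m$-gon, and $mA(2\pi/m)=nA(2\pi/n)$. Since $A(\alpha)/\alpha$ is strictly increasing, $m=n$. ∎

**Proof of Corollary 2.** If $P_i$ has $m_i$ sides, Euler's formula gives $\sum m_i\le6(k-\chi)=kn$. By (2.3),
$$\sum_i D(m_i,|P_i|)\le D(kn,|S|)=2\pi k.$$
So (2.4) applies to at least one face. ∎

## 3. Convexity: proof of Proposition A

Let $\operatorname{sn}$ solve $v''+Kv=0$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$, and put $\operatorname{cs}=\operatorname{sn}'$.

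Along a geodesic, a Killing field has constant tangential component, and its normal component solves $v''+Kv=0$. Every solution $v$ arises from a Killing field normal to that geodesic.

### 3.1. Stream functions

Let $T=OMC$ be a triangle with base $MC$ and legs $OM$, $OC$. We assume one of the following.

- The angle at $M$ is right, and all sides are shorter than $\pi/2$ if $K=1$.
- $K=-1$ and the angle at $M$ is obtuse. This case is needed only in §5.

The angles $\omega$ at $O$ and $\theta$ at $C$ are then acute. Let $u>0$ be the mixed ground state, with eigenvalue $\mu$. Let $r$ be the distance from $O$. Let $e\perp\nabla r$ be the unit vector pointing from $OM$ towards $OC$. On the legs, a prime denotes $\partial_r$.

We use the standard corner expansions [Gr]. The function $u$ is $C^2$ up to $O$, with $\nabla u(O)=0$. By reflection it is smooth at a right angle $M$. At a base vertex of angle $\beta$, put $\kappa=\pi/(2\beta)$. Then $D^ju=O(d^{\kappa-j})$ at distance $d$ from the vertex, and $u\asymp d^{\kappa}$ along the leg. At $C$ we have $\kappa>1$.

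If $\Delta f+\mu f=0$, then $\operatorname{div}(u^2\nabla(f/u))=0$. We may therefore define $\psi_f$ by
$$\partial_r\psi_f=-u^2\partial_e(f/u),\qquad \partial_e\psi_f=u^2\partial_r(f/u),\qquad\psi_f(O)=0. \tag{3.1}$$
It satisfies $\operatorname{div}(u^{-2}\nabla\psi_f)=0$, and hence the maximum principle. If $f=0$ on a leg, then $\partial_e\psi_f=0$ there. By Hopf's lemma, the extrema of $\psi_f$ are then attained on the other two closed sides. We use these principles only in right triangles, where all our functions $\psi_f$ are continuous on $\overline T$.

Take $f=\xi u$, where $\xi$ is a Killing field. On a leg, put $v=\langle\xi,e\rangle$. The Neumann condition and the Killing equation give
$$\partial_e(\xi u)=-(u''+\mu u)v-u'v'.$$
Therefore, on that leg,
$$\psi_{\xi u}(r)=W_v(r):=\int_0^r(\mu u^2-u'^2)\,v+uu'v(r). \tag{3.2}$$
On the base, let $x$ be arclength from $M$ and let $\nu$ be the outward normal. Then
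$$\frac{d}{dx}\psi_{\xi u}=-\langle\xi,\nu\rangle|\nabla u|^2. \tag{3.3}$$

**Lemma 3.**

(a) *On both legs $u'\le0$. Along the base, $|\nabla u|$ is nonincreasing from $M$ to $C$.*

*If the angle at $M$ is right and $v''+Kv=0$, then also:*

(b) *On $OM$, $W_v'\le0$ if $v(O)\le0\le v(M)$.*

(c) *On the open leg $OC$, $W_v'>0$ if $v(O),v(C)\ge0$ and $v\not\equiv0$.*

*Proof.* Making a leg Dirichlet strictly raises the first eigenvalue. Testing the equation with $(\xi u)_-$ thus gives the following principle. If $\xi u\ge0$ on the base and on one leg, and on the other leg $\xi u\ge0$ or $\partial_e(\xi u)=0$, then $\xi u\ge0$ in $T$. An obtuse corner causes no difficulty: there $\xi u=O(d^{-1/2})$, so the Phragmén–Lindelöf principle applies.

We apply this to five fields.

1. Let $\xi=\operatorname{sn}(r)e$, the rotation about $O$. It is normal to both legs and points inward along the base. So $\xi u>0$ in $T$, and $\xi u=0$ on the legs. By (3.1) and Hopf's lemma, $W_{\operatorname{sn}}'<0$ on $OM$ and $W_{\operatorname{sn}}'>0$ on $OC$. Since $W_{\operatorname{sn}}'=u[(\operatorname{sn}\cdot u')'+\mu\operatorname{sn}\cdot u]$, we get $u'\le0$ on $OM$.

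2. Let $\xi$ be the translation along $CO$ towards $O$. It points inward on the base. On $OM$, $\xi u=-u'\cos\omega\ge0$. On $OC$, $\partial_e(\xi u)=0$. So $\xi u\ge0$, which gives $u'\le0$ on $OC$.

3. Let $\xi$ be the translation along $CM$ towards $M$. On each leg its component towards $O$ is nonnegative, and $\xi u=0$ on the base. So $\xi u\ge0$. Its inward derivative on the base is $\xi|\nabla u|$, which is therefore nonnegative. This proves (a).

4. Let $\xi$ be the rotation about $M$ that turns the base inward. It is normal to $OM$, and its component along $OC$ points towards $O$. So $\xi u\ge0$, and $W_v'\le0$ on $OM$ for $v=-\operatorname{sn}(|OM|-r)$.

5. In the same way, the rotation about $C$ that turns the base inward gives $W_v'>0$ on $OC$ for $v=\operatorname{sn}(|OC|-r)$.

Nonnegative combinations of 1 and 4 give (b). Those of 1 and 5 give (c). ∎

### 3.2. Variation at fixed eigenvalue

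Now let $T$ be half of the isosceles triangle with $\mu=\lambda$ and apex angle $\alpha=2\omega\in I$. On the sphere, height $\pi/2$ gives $\mu=2<\lambda$. So the height is smaller than $\pi/2$, and §3.1 applies. Put $\ell=|OC|$.

By Hadamard's formula, $\mu$ has nonzero derivative in the height. Hence $T$ depends smoothly on $\omega$. All corner exponents of the isosceles triangle exceed $1$. The $W^{2,s}$ theory of [Gr], with $s>2$ close to $2$, and the implicit function theorem then show that its ground state, pulled back by smooth diffeomorphisms, depends smoothly on $\omega$ in $C^1$.

**Step 1: the first variation.** Keep the lines $MO$ and $MC$ fixed, and let $v$ be the outward normal velocity of $OC$. Then $v''+Kv=0$, and
$$\dot\omega=v'(0),\qquad\dot\theta=-v'(\ell),\qquad |T|^{\boldsymbol\cdot}=\int_0^\ell v.$$
Hadamard's formula and $\dot\mu=0$ give
$$W_v(\ell)=\int_0^\ell(\lambda u^2-u'^2)\,v\,dr=0. \tag{3.4}$$
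By Lemma 3(c), $v$ changes sign. So $v$ is a multiple of $\operatorname{sn}(r-r_*)$ with $0<r_*<\ell$. In particular, $\theta$ decreases as $\omega$ increases.

From now on use $-\theta$ as the parameter. Then $\dot\omega>0$ and
$$v=t\operatorname{cs}(\ell-r)-\operatorname{sn}(\ell-r),\qquad v(O)<0<v(C)=t.$$
The base length increases at the rate $t/\sin\theta>0$.

Put $\sigma=\int_0^\ell v$. Gauss–Bonnet gives $\dot\omega=1+K\sigma$, so
$$A'(\alpha)=\frac{\sigma}{1+K\sigma}. \tag{3.5}$$
Hence $KA'<1$, and $A''>0$ will follow from $\dot\sigma>0$.

**Step 2: $W_v\le0$ on $OC$.** Let $\xi$ be the Killing field equal to $ve$ on $OC$, and put $\psi=\psi_{\xi u}$.

On $OM$, the component $\langle\xi,e\rangle$ equals $v(O)\cos\omega<0$ at $O$. At $M$ it equals the constant tangential component along the base, which is $t\sin\theta>0$. So $\psi\le0$ on $OM$ by Lemma 3(b).

On the base, $\langle\xi,\nu\rangle$ is negative at $C$ and has at most one zero. By (3.3), the maximum of $\psi$ on the base is attained at an endpoint. Since $\psi(C)=0$ by (3.4), we have $\psi\le0$ on the base.

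Finally, $\xi u=0$ on $OC$. The maximum principle gives $W_v=\psi\le0$ there.

**Step 3: the variation seen from $C$.** Now place the triangles so that $C$ and the ray $CO$ stay fixed. The base rotates inward about $C$. The leg $OM$ has an outward normal velocity $w$, with $w''+Kw=0$ and
$$w(O)=\dot\ell\sin\omega,\qquad w'(O)=\dot\omega>0,\qquad w(M)=t/\sin\theta>0.$$

Let $\eta$ be the derivative of $u$ at a fixed point in this frame. It solves $\Delta\eta+\lambda\eta=0$. It belongs to $C^1(\overline T)$, by the regularity above and because $C$ is fixed. If a side moves with a Killing field $\xi$, then $\eta+\xi u$ satisfies the homogeneous boundary condition on that side. By (3.1)–(3.3):

- $\psi_\eta=0$ on $OC$;
- $\psi_\eta=W_w$ on $OM$;
- $\psi_\eta$ strictly decreases along the base from $M$ to $C$.

Thus $\psi_\eta\ge0$ on the base, and $W_w(M)>0$. Lemma 3(b) now excludes $w(O)\le0$. Hence
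$$\dot\ell>0. \tag{3.6}$$

Next let $\xi$ be the Killing field equal to $we$ on $OM$. On $OC$,
$$\langle\xi,e\rangle=w(O)\cos\omega\operatorname{cs}r+w'(O)\operatorname{sn}r>0,$$
so $\psi_{\xi u}\ge0$ there by Lemma 3(c). On the base, $\langle\xi,\nu\rangle$ vanishes at $M$ and so has constant sign. Thus $\psi_{\xi u}$ is monotone along the base, with nonnegative end values. Since $\xi u=0$ on $OM$, the maximum principle gives $W_w=\psi_{\xi u}\ge0$ on $OM$.

We have shown that $\psi_\eta\ge0$ on $\partial T$, and therefore in $T$. It vanishes on $OC$, where $e$ is the outward normal. By (3.1),
$$(\eta/u)'\le0\quad\text{on }OC. \tag{3.7}$$

**Step 4: conclusion.** Differentiate (3.4) in this frame, using the distance from $C$ as integration variable:
$$\dot t\,J+\lambda u(O)^2v(O)\dot\ell+2\int_0^\ell(\lambda u\eta-u'\eta')\,v\,dr=0,$$
where
$$J=\int_0^\ell(\lambda u^2-u'^2)\operatorname{cs}(\ell-r)\,dr.$$
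Lemma 3(c) and (a) give $0<J<\lambda u(O)^2\operatorname{sn}\ell$.

Integration by parts, Step 2 and (3.7) give
$$\int_0^\ell(\lambda u\eta-u'\eta')\,v\,dr=-\int_0^\ell W_v\,(\eta/u)'\,dr\le0.$$
The boundary term at $C$ vanishes, since by (3.4) it is $O(d^{2\kappa-1}d^{-\kappa})$ with $\kappa>1$.

Therefore $\dot t\,J\ge\lambda u(O)^2|v(O)|\dot\ell$, and
$$\dot\sigma=\dot t\operatorname{sn}\ell+v(O)\dot\ell\ \ge\ |v(O)|\,\dot\ell\left(\frac{\lambda u(O)^2\operatorname{sn}\ell}{J}-1\right)>0.$$
So $A''>0$.

By (3.6), $\ell$ decreases as $\alpha$ decreases in a component of $I$. If that component had a positive left endpoint, the triangles would converge to a nondegenerate triangle with $\mu=\lambda$. This contradicts the openness of $I$. Hence $I=(0,\alpha_*)$.

Since $\ell$ stays bounded as $\alpha\to0$, we have $A(0+)=0$. Positivity and convexity then give $A'>0$. ∎

## 4. Proposition B for $K\ge0$

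### 4.1. The cylinder

This subsection applies to all three values of $K$. Let the cell $Q$ have base angles $\pi a,\pi b$, and exterior angles $\pi c_j$ at its other vertices. Put
$$c=\sum_j c_j=1-\alpha(Q)/\pi.$$

Map the strip $\mathbb R\times(0,\pi)$ conformally onto $Q$, taking the line $t=\pi$ to the base. By reflection, the double of $Q$ becomes the cylinder $\mathcal C=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ with a metric $\rho_Q\,(dx^2+dt^2)$. The density $\rho_Q$ is even in $t$, has integral $2|Q|$, and satisfies
$$-\tfrac12\Delta\log\rho_Q=K\rho_Q+2\pi\sum_jc_j\delta_{(x_j,0)}. \tag{4.1}$$
Also $\rho_Q\asymp e^{2ax}$ as $x\to-\infty$, and $\rho_Q\asymp e^{-2bx}$ as $x\to+\infty$.

Conformal invariance gives
$$\mu(Q)=\inf\left\{\frac{\int_{\mathcal C}|\nabla u|^2}{\int_{\mathcal C}\rho_Q|u|^2}:\ 0\ne u\in H^1(\mathcal C),\ u|_{t=\pi}=0\right\}. \tag{4.2}$$
The denominator is continuous on $H^1$, because $\rho_Q\in L^s$ for some $s>1$.

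### 4.2. A correlation inequality

For $z=(x,t)$ put $G(z)=\log(\cosh x-\cos t)$, so that $\Delta G=4\pi\delta_0$. Let $\omega$ be a positive measure on $\mathcal C$ with mass $m<1$ and finite second moment. For $|\delta|<m$, put
$$F=\exp(\delta x-G*\omega),\qquad \mathcal T(\omega,\delta)=F\Big/\!\int F.$$

Write $G=|x|-H$. The function $e^H$ is bounded at infinity and is $O(|z|^{-2})$ at $0$. Jensen's inequality gives $e^{H*\omega}\le m^{-1}e^{mH}*\omega$. Hence, for $1\le s<1/m$ and all integers $j$,
$$\|F\|_{L^s(\{j\le x\le j+1\})}\le C e^{-(m-|\delta|)|j|}. \tag{4.3}$$
The constant is uniform over measures of mass $m$ with bounded second moment. In particular, $\mathcal T$ is well defined.

For $k\in\mathbb R\times\mathbb Z$, write $\hat\omega(k)=\int e^{ik\cdot z}d\omega$. The next lemma adapts Ginibre's duplication argument [Gi], in the form with phases due to Messager, Miracle-Solé and Pfister [MMP].

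**Lemma 4.** *Let $\omega,\omega_0$ be two such measures of mass $m$, with $|\hat\omega|\le\hat\omega_0$. Then $p=\mathcal T(\omega,\delta)$ and $q=\mathcal T(\omega_0,0)$ satisfy $|\hat p|\le\hat q$.*

*Proof.* Replace $G$ by its heat regularization $G_\tau$. Since $G$ is subharmonic, $G_\tau\downarrow G$ as $\tau\downarrow0$. By monotone convergence it suffices to treat $\tau>0$. We have
$$-G_\tau(z)=\text{const}+\frac1\pi\int_{\mathbb R\times\mathbb Z}(\cos k\cdot z-1)\frac{e^{-\tau|k|^2}}{|k|^2}\,dk.$$

We claim that the kernel $p(y+z)q(y-z)$ on $\mathcal C\times\mathcal C$ is positive semidefinite. Write $\hat\omega(k)=Je^{i\phi}$ and $\hat\omega_0(k)=J_0\ge J\ge0$. Up to an additive constant and a positive factor, the frequency $k$ contributes to the logarithm of this kernel the term
$$\begin{aligned}&J\cos(k\cdot(y+z)-\phi)+J_0\cos k\cdot(y-z)\\&\qquad=2J\cos(k\cdot y-\tfrac\phi2)\cos(k\cdot z-\tfrac\phi2)+(J_0-J)\cos k\cdot(y-z).\end{aligned}$$
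This is positive semidefinite. Sums, products, exponentials and pointwise limits preserve that property. The drift $\delta$ contributes a factor of the form $g(y)g(z)$ with $g>0$. Integrating over $|k|>\varepsilon$ and letting $\varepsilon\to0$ proves the claim.

The map $(y,z)\mapsto(y+z,y-z)$ sends Haar measure to a multiple of itself. So for any $k$ and $\phi$, the number $\hat q(k)-\operatorname{Re}(e^{-i\phi}\hat p(k))$ is a positive multiple of
$$\iint\sin(k\cdot y-\tfrac\phi2)\sin(k\cdot z-\tfrac\phi2)\,p(y+z)q(y-z)\,dy\,dz\ \ge0.\qquad∎$$

### 4.3. Comparison with the isosceles triangle

Let $K\ge0$ and $\alpha(Q)\ge\Gamma(|Q|)$. Then $\alpha(Q)>K|Q|$, so $m:=a+b<1$ by (2.1). There is also an isosceles triangle $T$ with $\alpha(T)=\alpha(Q)$ and $|T|=|Q|$. Its base angles are $\pi m/2$.

Place its apex at $0\in\mathcal C$, and put $p=\rho_Q/(2|Q|)$ and $q=\rho_T/(2|Q|)$. We claim that
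$$|\hat p|\le\hat q. \tag{4.4}$$
For $K=0$, Li [L] obtained this by an explicit computation.

Put $\varepsilon=K|Q|/\pi$, so that $c+\varepsilon=m$. A harmonic function of linear growth on $\mathcal C$ is affine in $x$. So (4.1) and the asymptotics at the ends give
$$p=\mathcal T\Big(\sum_jc_j\delta_{(x_j,0)}+\varepsilon p,\ a-b\Big).$$
If $K=0$, then $q=\mathcal T(c\delta_0,0)$, and Lemma 4 gives (4.4).

If $K=1$, define
$$q_0=\delta_0,\qquad q_{i+1}=\mathcal T(c\delta_0+\varepsilon q_i,0).$$
Lemma 4 and induction give $|\hat p|\le\hat q_{i+1}\le\hat q_i$. Expanding at $k=0$ shows that the second moments of the even measures $q_i$ are bounded. So $q_i$ converges weakly to a probability measure $q_\infty$ with $|\hat p|\le\hat q_\infty$.

We have $G*q_i\to G*q_\infty$ in $L^1_{\rm loc}$. Together with the uniform bound (4.3), this gives
$$q_\infty=\mathcal T(c\delta_0+\varepsilon q_\infty,0).$$
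By (4.3), $G*q_\infty-|x|$ is continuous and has limits at both ends. Therefore $2|Q|q_\infty$ is a conformal metric of curvature $1$ on the sphere $\mathcal C\cup\{\pm\infty\}$. Its cone angles are $2\alpha(Q)$ at $0$ and $\pi m$ at each end.

By Luo and Tian [LT], the Riemann sphere carries at most one conformal metric of curvature $1$ with prescribed cone angles in $(0,2\pi)$ at three or more prescribed points. So $q_\infty=q$, which proves (4.4).

We finish with Li's argument [L, Lemma 2.2]. Let $u$ be the minimizer in (4.2), which is even in $t$. Extend it from $|t|<\pi$ antiperiodically in $t$, so that its Fourier transform is defined on $\mathbb R\times(\mathbb Z+\frac12)$. Define $u_*$ by $\hat u_*=|\hat u|$.

The function $u_*$ has the same Dirichlet integral as $u$. It is even and antiperiodic in $t$, so it vanishes at $t=\pi$. With a fixed positive constant $C$,
$$\int p|u|^2=C\iint\hat p(k-k')\hat u(k)\overline{\hat u(k')}\ \le\ C\iint\hat q(k-k')|\hat u(k)||\hat u(k')|=\int q|u_*|^2.$$
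This computation is made first for bounded frequency support, and extends by continuity. Hence $\mu(Q)\ge\mu(T)$, and $\mu(T)\ge\lambda$ by (2.2).

Suppose $\mu(Q)=\lambda$. The terms in which $k$ and $k'$ have the same second coordinate then show that $|\hat p(\xi,0)|=\hat q(\xi,0)$ on a set of positive measure. By analyticity,
$$\int e^{\tau x}p\int e^{-\tau x}p=\Big(\int e^{\tau x}q\Big)^2\qquad\text{for }|\tau|<2\min(a,b).$$
The left side blows up as $\tau\uparrow2\min(a,b)$. The right side is finite for $|\tau|<a+b$. So $a=b$. ∎

## 5. Proposition B for $K=-1$

Here the curvature term has the wrong sign for Lemma 4. We first reduce to triangles by a different argument.

**Lemma 5.** *Let $Q$ be a hyperbolic cell with $\alpha(Q)>0$. Let $T$ be the triangle with the same base angles and with apex angle $\alpha(Q)$. Then $|T|=|Q|$ and $\mu(Q)\ge\mu(T)$.*

*Proof.* By (2.1), the three angles sum to $\pi-|Q|$. So $T$ exists and has area $|Q|$. Place its apex at $0\in\mathcal C$. We first prove that every continuous compactly supported $g\ge0$ satisfies
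$$\int_{\mathcal C}g\rho_Q\le\sup_{y\in\mathcal C}\int_{\mathcal C}g\,\rho_T(\cdot-y). \tag{5.1}$$
We may assume that $g\not\equiv0$ and that its positive level sets have measure zero. Indeed, $ge^{\varepsilon x}$ has this property for all but countably many $\varepsilon$.

*An extremal problem.* Identify $\mathcal C\cup\{\pm\infty\}$ conformally with the round unit sphere. Until (5.1) is proved, densities, integrals and $\Delta$ refer to the round metric. Let $Z\subset\mathcal C$ be a compact annulus containing $\operatorname{supp}g$ and the points $(x_j,0)$.

For a probability measure $\sigma$ on $Z$, put
$$m_\sigma=(1-a)\delta_{-\infty}+(1-b)\delta_{+\infty}+c\sigma,\qquad V_\sigma(z)=-\int\log|z-y|\,dm_\sigma(y),$$
where $|z-y|$ is chordal distance.

The numbers $1-a$, $1-b$ and $c$ are less than $1$. By Jensen's inequality, the functions $e^{2V_\sigma}$ are bounded in $L^{s'}$ for some $s'>1$. They therefore depend continuously on $\sigma$, from the weak topology to $L^s$, for fixed $s\in(1,s')$.

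The equation
$$\Delta f=e^{2V_\sigma}e^{2f}-|Q|/(2\pi)$$
has a unique solution $f\in W^{2,s}$, found by minimizing a strictly convex coercive functional. Put $\varphi=V_\sigma+f$ and $\rho=\rho_\sigma=e^{2\varphi}$. The operator $-\Delta+2\rho:W^{2,s}\to L^s$ is invertible, so $f$ depends smoothly on $e^{2V_\sigma}\in L^s$. We have
$$-\Delta\varphi+1=2\pi m_\sigma-\rho. \tag{5.2}$$

By uniqueness, $\sigma=c^{-1}\sum c_j\delta_{(x_j,0)}$ gives the double of $Q$. Likewise $\sigma=\delta_y$ gives the double of $T$, translated by $y$.

The continuous functional $L(\sigma)=\int g\rho_\sigma$ has a maximizer $\sigma$. To prove (5.1), it suffices to show that $\sigma$ is a point mass.

*First variation.* Let $\Phi\in W^{2,s}$ solve
$$(-\Delta+2\rho)\Phi=2\rho g.$$
It is Hölder continuous and nonnegative, and $\Phi_*:=\max_Z\Phi>0$.

Along an admissible path $\sigma+\varepsilon\chi$, let $k=\dot\varphi$. By (5.2), $(-\Delta+2\rho)k=2\pi c\chi$. Hence
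$$\dot L=2\int g\rho k=2\pi c\int\Phi\,d\chi.$$
Maximality shows that $\Psi:=\Phi_*-\Phi$ vanishes on $\operatorname{supp}\sigma$.

Outside $Z$ we have $(-\Delta+2\rho)\Psi=2\rho\Phi_*\ge0$, so $\Psi\ge0$ everywhere. Also
$$\Delta\Psi=2\rho(g-\Phi).$$
Thus $g=\Phi_*$ almost everywhere on $\{\Psi=0\}$. By our assumption on $g$, it follows that $\Psi>0$ almost everywhere.

*Second variation.* Suppose $\sigma$ is not a point mass. Choose $\chi\ne0$ of total mass zero, with bounded density relative to $\sigma$. Both signs of $\varepsilon$ are then admissible. Logarithmic potentials lie in every $L^q$ with $q<\infty$, so we may differentiate twice.

From (5.2), $(-\Delta+2\rho)\ddot\varphi=-4\rho k^2$. Hence
$$\ddot L=\int g\rho\,(2\ddot\varphi+4k^2)=4\int\rho(g-\Phi)k^2=2\int k^2\Delta\Psi.$$
Let a subscript $\tau$ denote heat regularization. Then
$$\int k_\tau^2\Delta\Psi\ \ge\ 2\int\Psi k_\tau\Delta k_\tau=4\int\Psi k_\tau(\rho k)_\tau-4\pi c\int\Psi k_\tau\chi_\tau.$$
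The last integral tends to $0$ with $\tau$. Indeed, $\|k_\tau\|_\infty=O(|\log\tau|)$. Moreover $\int\Psi|\chi_\tau|=O(\tau^\gamma)$ for some $\gamma>0$, because $\Psi$ is Hölder continuous and vanishes on $\operatorname{supp}\chi$.

Thus $\ddot L\ge8\int\Psi\rho k^2>0$, contradicting maximality. This proves (5.1).

*Rearrangement.* Return to the flat cylinder. On $0<t<\pi$, the function $h=\partial_t\log\rho_T$ satisfies $\Delta h=2\rho_Th$. It vanishes at both ends, and on the boundary away from the apex. Near the apex, $h=-2ct/|z|^2+o(1/|z|)$. So $h_+$ is subharmonic and is $o(1/|z|)$ there, and Phragmén–Lindelöf gives $h\le0$. Thus $\rho_T$ is nonincreasing in $|t|\in(0,\pi)$.

Let $u$ be smooth, compactly supported and zero on $t=\pi$. Let $u_*$ be the symmetric decreasing rearrangement of $|u(\cdot+y)|$ on each circle $x=\text{const}$. It vanishes on $t=\pi$, because $u$ has a zero on each circle. This rearrangement does not increase the Dirichlet integral [B]. By the Hardy–Littlewood inequality and (4.2),
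$$\int\rho_T(\cdot-y)u^2\le\int\rho_Tu_*^2\le\frac1{\mu(T)}\int|\nabla u|^2.$$
Apply (5.1) with $g=u^2$. Such $u$ are dense in the space in (4.2), so $\mu(Q)\ge\mu(T)$. ∎

By Lemma 5, it remains to prove Proposition B for a triangle $T$ with apex angle $\alpha\ge\Gamma(|T|)$.

**A right base angle.** Double $T$ across the perpendicular leg. This gives an isosceles triangle with the same $\mu$. Since $2\alpha\ge2\Gamma(|T|)>\Gamma(2|T|)$, (2.2) gives $\mu(T)>\lambda$.

**An obtuse base angle.** Write $T=OMC$, with the obtuse angle at $M$. Start from the right triangle with the same apex angle and area. Increase its angle at $M$ until we reach $T$, keeping the area and the two rays from $O$ fixed.

The outward velocity $v$ of the base has $\int v=0$ and increases from $M$ to $C$. It is therefore a positive multiple of $\sinh x$, where $x$ is signed distance from the midpoint. Hadamard's formula applies, since the corner exponents exceed $\frac12$. With $\int u^2=1$, Lemma 3(a) gives
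$$\dot\mu=-\int_{MC}|\nabla u|^2v\ \ge0.$$
So $\mu(T)>\lambda$ by the previous case.

**Two acute base angles.** Put $\gamma_i=\pi/2-\beta_i>0$. Let $B$ be the inverse of $s\mapsto\Gamma(s)+s$, which is increasing and convex. By (2.1), the hypothesis says that $|T|\le B(\gamma_1+\gamma_2)$. Hence
$$|T|\le\tfrac12B(2\gamma_1)+\tfrac12B(2\gamma_2).$$

Slide a perpendicular along the base until it cuts $T$ into two nonempty cells $Q_i$ with $|Q_i|\le\frac12B(2\gamma_i)$. The base angles of $Q_i$ are $\beta_i$ and $\pi/2$. Therefore
$$2\alpha(Q_i)=2\gamma_i-2|Q_i|\ge\Gamma(2|Q_i|)>0.$$
Lemma 5 compares $Q_i$ with a right triangle whose double satisfies the hypothesis of (2.2). Hence $\mu(Q_i)\ge\lambda$, and
$$\mu(T)\ge\min_i\mu(Q_i)\ge\lambda.$$
If $\mu(T)=\lambda$, the ground state of $T$ restricts to the ground state of each $Q_i$. It therefore satisfies the Neumann condition on the cut. ∎

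## 6. The partition: proof of Proposition C

We adapt the recursive cutting of [W, L]. The use of initial segments of shortest paths is Wang's idea.

In a projective chart (gnomonic or Klein), our polygons are Euclidean polygons. Triangulations and shortest paths are taken in this chart. Angles and areas are measured in $M_K$.

A *piece* is a polygon $U\subset P$ whose boundary is divided at two points $E,F$ into two chains:

- an *outer chain*, contained in $\partial P$ and consisting of $j\ge1$ maximal segments;
- an *inner chain*, whose interior vertices are convex vertices of $U$.

The inner chain is allowed to meet $\partial P$. Let $\alpha(U)$ be $\pi$ minus the total turning of the inner chain. Call $U$ *good* if $\alpha(U)\ge D(j,|U|)$.

For a good piece, $D(j,|U|)\le\pi$. This gives the following observation.

$(*)$ Inside a good piece with $j$ outer segments, any piece with a straight inner chain and at most $j$ outer segments is good.

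### The first cut

Triangulate $P$ by diagonals. Each diagonal divides the sides and the area of $P$ into two parts. By (2.3), the two values of $D$ sum to at most $2\pi$. Orient each edge of the dual tree towards a part with the larger value, and choose a triangle that is a sink.

Let $U_i$, for $i=1,2,3$, be the region beyond side $i$ of this triangle, and let $m_i$ be its number of outer segments. If side $i$ lies on $\partial P$, put $U_i=\emptyset$ and $m_i=1$. Then $\sum m_i=m$ and $D(m_i,|U_i|)\le\pi$.

For $X$ in the closed triangle, let $U_i(X)$ be $U_i$ together with the triangle spanned by $X$ and side $i$. Let $\theta_i(X)$ be the angle that side $i$ subtends at $X$, with value $\pi$ at the endpoints of that side. This function is upper semicontinuous. So the sets
$$F_i=\{X:\theta_i(X)\ge D(m_i,|U_i(X)|)\}$$
are closed.

They cover the triangle by (2.3), and $F_i$ contains side $i$. By the dual form of the Knaster–Kuratowski–Mazurkiewicz lemma, they have a common point $X$. The nonempty sets $U_i(X)$ are good pieces that partition $P$.

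It remains to partition a good piece $U$ into good cells. We use induction on $j$.

### Reduction to end angles less than $\pi$

First, no polygon $U'\subset U$ can have all but one of its vertices among the interior vertices of the inner chain, with the same angles as $U$. Otherwise Gauss–Bonnet would give $K|U'|>\alpha(U)$. But
$$\alpha(U)\ge\Gamma(|U|)>\max(0,K|U|).$$

If the angle at $E$ equals $\pi$, this remark shows that $j\ge2$. Transfer the first outer segment to the inner chain and use induction.

If the angle at $E$ exceeds $\pi$, prolong the inner chain straight through $E$ until it meets $\partial U$ at a point $Y$. By the remark, $Y$ is not on the closed inner chain. The chord $EY$ therefore gives two pieces.

One has the same opening as $U$ and fewer outer segments, so it is good. The other has the straight inner chain $EY$ and is good by $(*)$. It has fewer than $j$ outer segments unless $Y$ is interior to the last one. In that case both its end angles are less than $\pi$.

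The same argument applies at $F$. We may thus assume that both end angles are less than $\pi$. If $j=1$, then $U$ is convex and is a good cell.

### Cutting when $j\ge2$

Fix an interior vertex $Z$ of the outer chain. For $X$ on the inner chain, the shortest path from $X$ to $Z$ in $\overline U$ is unique and depends continuously on $X$. It bends only at reflex vertices, all of which are interior vertices of the outer chain. Let $V(X)$ be the first interior vertex of the outer chain on this path.

For $X\ne E,F$, the segment $XV(X)$ is a chord. It divides $U$ into a piece $U_E(X)$ adjacent to $E$ and a piece $U_F(X)$ adjacent to $F$. Their areas, their numbers of outer segments and their openings add up to those of $U$. By (2.3), at least one of the two is good.

Let $\mathcal E$ be the closure of $\{E\}\cup\{X:U_E(X)\text{ is good}\}$, and define $\mathcal F$ likewise. These nonempty closed sets cover the inner chain. So they have a common point $X$.

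Suppose first that $X\ne E,F$. There is a sequence $X_i\to X$ with $U_E(X_i)$ good and $V(X_i)=V'$ constant. There is a similar sequence for $U_F$, with a vertex $V''$. Both $XV'$ and $XV''$ are initial parts of the shortest path from $X$, so one contains the other. Cut $U$ along the longer one, and count all boundary on this cut as inner chain.

The component adjacent to $E$ is a piece with opening $\lim\alpha(U_E(X_i))$. Each of its points belongs to $U_E(X_i)$ for large $i$, and its outer segments are among those of $U_E(X_i)$. So it is good. The same holds for the component adjacent to $F$.

Every other component is bounded by a part of the cut and an arc of the outer chain, and is good by $(*)$. All components have fewer than $j$ outer segments.

If $X=E$, use only the sequence for $U_F$, and cut along $EV''$. The component adjacent to $F$ is good as before, and the first outer segment no longer belongs to its outer chain. All other components have straight inner chains and lack the last outer segment. The case $X=F$ is symmetric.

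Induction completes the proof of Proposition C, and with it the proofs of Theorem 1 and Corollary 2. ∎
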